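\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools,enumitem,tikz-cd}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\UU}{\mathcal U}
\newcommand{\Sn}[1]{\mathbb S^{#1}}
\newcommand{\Sph}{\mathcal S}
\newcommand{\RP}{\mathbb R\mathrm P}
\newcommand{\B}{\mathrm B}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\esd}{\operatorname{esd}}
\newcommand{\RR}{\mathcal R}
\newcommand{\hq}{/\!\!/}
\newcommand{\pre}[1]{\langle #1\rangle}

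\begin{document}

\title{Symmetries of spheres and the classical groups in univalent foundations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cagne, Buchholtz, Kraus and Bezem computed the components and the fundamental
group of the type $\Sn n=\Sn n$ in univalent foundations. We identify the whole
type. For every $n$ it is the realization of the classical simplicial set of
self-equivalences of the sphere. It receives a homomorphism from the orthogonal
group $\OO(n+1)$ which accounts for both known invariants, and for $n=2$ it
splits as in Hansen's theorem. To prove this we define the geometric realization
of simplicial sets, using no additional axioms, and from it the classifying
types $\BO(n)$, $\mathrm{BU}(n)$ and $\mathrm{BSp}(n)$ as functions of $n$.
In particular, $\Sn3$ is a loop space.
\end{abstract}

\maketitle

\section{Introduction}

Homotopy type theory~\cite{HoTT} treats types as spaces, and its theorems hold in
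every Grothendieck $\infty$-topos~\cite{Shulman}. In exchange, any space that a
topologist obtains from geometry must be rebuilt from the rules of type theory.
This has been done for spheres and for real projective spaces~\cite{BR17}, among
others. Most Lie groups and their classifying spaces have remained out of reach.

Cagne, Buchholtz, Kraus and Bezem~\cite{CBKB} studied the higher group
$\Sn n=\Sn n$ of symmetries of the $n$-sphere. They showed that
$(\Sn1=\Sn1)\simeq\Sn1+\Sn1$, and that for $n\ge2$ there are two equivalent
components, each with fundamental group $\ZZ/2$
\cite[Thms.~2.1 and 7.7]{CBKB}. This describes the $1$-truncation. In their
conclusion they ask for a type-theoretic proof of Hansen's
theorem~\cite{Hansen}, which gives the whole homotopy type for $n=2$, and they
point to the open problems of defining $\mathrm{BSO}(3)$ and $\mathrm{BSU}(2)$.
The closest earlier result on the latter is the H-space structure on $\Sn3$ of
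Buchholtz and Rijke~\cite{BR18}. Synthetic work on spheres has continued, see
for instance~\cite{BCM}, but we know of no solution to these problems.

A topologist would obtain all these spaces by realizing simplicial sets. In type
theory, gluing simplices of unbounded dimension seems to require an infinite
tower of coherences; see~\cite{Buchholtz} for this circle of questions. The best
known of them, the definition of semi-simplicial types, is still
open~\cite{Altenkirch}. We show that realization can be defined nonetheless.
Following Kan and Thurston~\cite{KT}, we first replace each simplex by an acyclic
$1$-type. Gluing $1$-types is a matter of ordinary algebra. We then collapse the
acyclic pieces again. Being constant on an acyclic type is a
\emph{proposition}, so this second step introduces no coherence data.

\medskip
\paragraph{\bf Setting and assumptions.}
We use the type theory of~\cite{HoTT} with univalent universes, natural numbers
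and pushouts. Truncations, set quotients and sequential colimits can be built
from these~\cite{Rijke}. We do not assume excluded middle, any form of choice,
resizing, or Whitehead's principle. Indices such as $n$ range over the
\emph{type} $\NN$, so a statement ``for all $n$'' is proved by a single term.

We freely use the flattening lemma, descent for pushouts and sequential colimits,
and the commutation of these colimits with each other. Sequential colimits
commute with identity types and preserve truncation levels~\cite{SvDR}.
A $k$-\emph{equivalence} is a map inducing an equivalence of $k$-truncations.
An injection of sets is \emph{complemented} if membership in its image is
decidable. We write
\[
 \Sph_n:\equiv\sum_{X:\UU}\lVert \Sn n=X\rVert,\qquad
 \Sph_n^\bullet:\equiv\sum_{X:\Sph_n}X ,
\]
so that $\Omega\Sph_n\simeq(\Sn n=\Sn n)$.

\medskip
\paragraph{\bf Contributions and overview of the paper.}
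Let $M_n$ be the classical Kan complex of self-maps of the $n$-sphere, recalled in
Section~\ref{sec:n}. It is built from sets only. Let $\widetilde\Omega$ be the
universal cover of the component of the constant loop in $\Omega^2\Sn2$.

\begin{thm}\label{thm:main}
There is a geometric realization $|{-}|$ from simplicial sets to types, and there
is a family of pointed connected types $\BO(n)$, $n:\NN$, with $\BO(0)$
contractible, such that the following hold. Write $\OO(n):\equiv\Omega\BO(n)$.
\begin{enumerate}
\item For all $n$ we have $(\Sn n\to\Sn n)\simeq|M_n|$. For all $n,k\ge1$ the group
$\pi_k(\Sn n=\Sn n)$ is the combinatorial homotopy group $\pi_k(M_n)$ at the identity.
\item For all $n$ there is a fiber sequence $\Sn n\to\BO(n)\to\BO(n+1)$. The
resulting homomorphism of higher groups $J_n:\OO(n+1)\to(\Sn n=\Sn n)$ is a
$1$-equivalence, and it is an equivalence for $n\le1$.
\item $(\Sn2=\Sn2)\simeq\OO(3)\times\widetilde\Omega$ and
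$\OO(3)\simeq\mathbf 2\times\RP^3$.
\end{enumerate}
\end{thm}

The topological counterparts of these statements are classical. What is new is
that they can be formulated and proved in type theory, uniformly in $n$.
Section~\ref{sec:acyclic} constructs the acyclic simplices, and
Section~\ref{sec:real} defines realization and shows that it preserves fibers and
mapping spaces. Section~\ref{sec:groups} constructs $\BO(n)$, $\mathrm{BU}(n)$ and
$\mathrm{BSp}(n)$, and hence $\mathrm{BSO}(3)$ and $\mathrm{BSU}(2)$.
Parts (i) and (ii) are proved in Section~\ref{sec:n}, and part (iii) in
Section~\ref{sec:2}. Both sections use the results of~\cite{CBKB}.
Section~\ref{sec:concl} discusses what remains open.

\section{Acyclic simplices}\label{sec:acyclic}

A \emph{groupoid} will always be strict, that is, it has a set of objects.
A group is a groupoid with one object. A groupoid $\mathcal G$ has a classifying
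$1$-type $\B\mathcal G$, its Rezk completion~\cite[Sec.~9.9]{HoTT}. A map of
$1$-types is \emph{faithful} if it is injective on identity types, or equivalently
$0$-truncated. For $\B$ of a functor this is faithfulness in the usual sense.
A type is \emph{acyclic} if its suspension is contractible. A map is an
\emph{epimorphism} if precomposition with it is an embedding, for every target.
We rely on three known results.
\begin{enumerate}[label=(F\arabic*)]
\item A type $D$ is acyclic if and only if $D\to\mathbf1$ is an epimorphism, that
is, the constants map $Y\to(D\to Y)$ is an embedding for all $Y$. Epimorphisms are
stable under composition, pullback and pushout~\cite[Sec.~2]{BdJR}.
\item There is a group $A$, Higman's group, such that $\B A$ is acyclic and $A$ has
an element $a$ of infinite order~\cite{BdJR}. Thus $a$ defines a faithful map
$\Sn1\to\B A$.
\item The pushout of a span of faithful maps between $1$-types is a $1$-type, and
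its two inclusions are faithful~\cite{Warn}.
\end{enumerate}

Write $\Delta^m$ for the representable \emph{semi}-simplicial set and
$\partial\Delta^m$ for its boundary. A \emph{finite complex} is a complemented
semi-simplicial subset of some $\Delta^N$. The goal of this section is the
following result.

\begin{thm}\label{thm:T}
There is a colimit-preserving functor $T$ from semi-simplicial sets to groupoids
such that the objects of $TX$ are the vertices of $X$, every $\B T\Delta^m$ is
acyclic, and $TL\to TK$ is faithful for all finite complexes $L\subseteq K$.
\end{thm}

The construction adapts Maunder's proof~\cite{Maunder} of the Kan--Thurston
theorem, including an embedding trick of Baumslag, Dyer and Heller~\cite{BDH}.
We replace the usual normal form and homology arguments by (F3) and (F1).

\begin{lem}\label{lem:B}
The operation $\B$ preserves set-indexed sums, sequential colimits, and pushouts
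of two faithful functors one of which is a complemented injection on objects.
\end{lem}
\begin{proof}
In each case the sets of objects form a colimit of types. Let $Y$ be a $1$-type.
A map $\B\mathcal G\to Y$ consists of a function $o$ on objects and a functor,
identical on objects, from $\mathcal G$ to the groupoid with hom-sets $o(x)=o(y)$.
The universal property of the colimit of groupoids therefore shows that its
classifying type is the $1$-truncation of the colimit of the classifying types.
That colimit is already a $1$-type; for pushouts this is (F3).
\end{proof}

We define $T$ together with a colimit-preserving functor $U$ from semi-simplicial
sets to groups and a natural functor $\phi:TX\to UX$. It suffices to define them
on $\Delta^m$ by recursion on $m$, giving at each step the maps out of their values
on $\partial\Delta^m$. Groupoids and groups form ordinary cocomplete categories,
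so this recursion raises no coherence problem.

Let $T\Delta^0$ and $U\Delta^0$ be trivial. For $m\ge1$, put
$C:\equiv T\partial\Delta^m$ and $V:\equiv U\partial\Delta^m$, so that we already
have $\phi:C\to V$.
\begin{itemize}
\item $T\Delta^m$ has objects $0,\dots,m$ and each of its hom-sets is $V$.
The functor $C\to T\Delta^m$ is the identity on objects and $\phi$ on morphisms.
\item $U\Delta^m$ is the pushout of groupoids $V\sqcup_C(C\times A)$. It has one
object and receives a map from $V$. Let $a_u$ be the image in it of $(\id_u,a)$.
\item $\phi:T\Delta^m\to U\Delta^m$ sends $g:u\to w$ to $a_w\,g\,a_u^{-1}$.
\end{itemize}
For $h:u\to w$ in $C$ we have $a_w\phi(h)=\phi(h)a_u$, since the corresponding
equation holds in $C\times A$. So the new $\phi$ extends the old one.

\begin{proof}[Proof of Theorem~\ref{thm:T}]
We prove the following for each finite complex $K$, by induction on its number of
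simplices:
\begin{enumerate}[label=(\alph*)]
\item $TL\to TK$ and $UL\to UK$ are faithful for all finite complexes $L\subseteq K$;
\item $\phi:TK\to UK$ is faithful;
\item $\B UK$ is acyclic.
\end{enumerate}
This suffices, because $\B T\Delta^m\simeq\B U\partial\Delta^m$.

The claims are clear for empty $K$. Otherwise write $K=K'\cup\sigma$ with $\sigma$
a maximal simplex, of dimension $m$. If $m=0$, then $TK=TK'+\mathbf 1$ and $UK=UK'$,
and the claims follow from those for $K'$. Let $m\ge1$, and let $C$ and $V$ be as
above. The induction hypothesis for $\partial\sigma$ and $K'$ shows that
$C\to V$, $C\to TK'$, $V\to UK'$ and $TK'\to UK'$ are faithful. Put
$W:\equiv\B UK'$. By Lemma~\ref{lem:B},
\[
 \B TK\simeq \B TK'\sqcup_{\B C}\B V,\qquad
 \B UK\simeq W\sqcup_{\B C}(\B C\times\B A).
\]
By (F3), both $TK'\to TK$ and $UK'\to UK$ are faithful. This gives (a), since for
$L\ne K$ we may choose $\sigma$ outside $L$.

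The retraction $\B UK\to W$ is a pushout of the projection
$\B C\times\B A\to\B C$. It is therefore an epimorphism. So is $W\to\mathbf1$,
and (c) follows.

For (b), note that the elements $a_u$ form a natural isomorphism between
$\phi:T\Delta^m\to U\Delta^m$ and the composite $T\Delta^m\to V\to U\Delta^m$.
Hence $\B\phi$ factors as
\[
 \B TK'\sqcup_{\B C}\B V\longrightarrow W\sqcup_{\B C}W
 \xrightarrow{\ j\ } W\sqcup_{\B C}(\B C\times\Sn1)
 \longrightarrow W\sqcup_{\B C}(\B C\times\B A).
\]
Here $j$ is the inclusion on both copies of $W$, and it sends the gluing path at
$c$ to the loop $\{c\}\times\Sn1$. The first map is a composite of two pushouts of
faithful maps along faithful maps, and the third is one such pushout. Both are
faithful by (F3).

It remains to treat $j$. Its codomain maps to $\Sn1$, and the fiber of this map
is a covering of the codomain. By flattening, this covering is
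$(\ZZ\times W)\sqcup_{\ZZ\times\B C}\B C$, that is, $\ZZ$ copies of $W$ glued along
$\B C$. The map $j$ lifts to the inclusion of two consecutive copies. This
inclusion has a retraction, which folds all the other copies onto one of the two.
Coverings and maps with a retraction are faithful, so $j$ is faithful.
\end{proof}

\section{Realization of simplicial sets}\label{sec:real}

We write $\Delta[m]$ for the representable \emph{simplicial} set. In this section
we prove the following theorem and derive its consequences for fibrations and
mapping spaces.

\begin{thm}\label{thm:real}
There is a functor $|{-}|$ from simplicial sets to types with these properties.
\begin{enumerate}
\item It preserves set-indexed sums and sequential colimits. It sends every square
that is a pushout of types in each degree to a pushout.
\item The nerve of a finite poset with a greatest element has contractible realization.
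\item The set truncation of $|X|$ is naturally $\pi_0X$.
\end{enumerate}
\end{thm}

The pushouts in (i) include pushouts along complemented inclusions and unions of
two simplicial subsets. The meaning of ``functor'' is made precise in
Remark~\ref{rem:coh}.

\subsection{The construction}

\begin{defi}
For a semi-simplicial set $X$, let $\pre X$ be the pushout of
\[
 \B TX\longleftarrow\sum_{m:\NN}\,\sum_{x:X_m}\B T\Delta^m
 \longrightarrow\sum_{m:\NN}X_m .
\]
Let $\Delta^\infty$ be the union of the $\Delta^N$. Its $m$-simplices are the
sequences $n_0<\dots<n_m$ in $\NN$. For a simplicial set $X$, forget its
degeneracies and define $|X|:\equiv\pre{X\times\Delta^\infty}$, where the product
is taken degreewise.
\end{defi}

Multiplying by $\Delta^\infty$ is a device of Segal~\cite{Segal}. It ensures that
the vertices of each simplex are distinct. For every type $Y$ we have
\begin{equation}\label{eq:UP}
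 (\pre X\to Y)\simeq\sum_{g:\B TX\to Y}\ \prod_{m:\NN}\prod_{x:X_m}
 \bigl(g\circ\B Tx\text{ is constant}\bigr),
\end{equation}
where ``is constant'' denotes the fiber of $Y\to(\B T\Delta^m\to Y)$.
By Theorem~\ref{thm:T} and (F1), this fiber is a proposition.

\begin{rem}\label{rem:coh}
A strictly commuting diagram of semi-simplicial sets gives a strictly commuting
diagram of groupoids, hence a coherent diagram of $1$-types $\B TX$.
By~\eqref{eq:UP} the maps of this diagram extend uniquely to the types $\pre X$.
Restriction from $\pre X$ to $\B TX$ is an embedding of function types, so it is
an equivalence on all their iterated identity types. Hence every homotopy and
higher homotopy of the diagram also extends, with a contractible type of choices.
In this way $\pre{-}$ and $|{-}|$ take strict diagrams of any fixed finite shape,
and sequences of such diagrams, to coherent ones. We use only finitely many
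shapes, such as squares, cubes and squares of squares, and none of them depends
on a variable.
\end{rem}

\begin{lem}\label{lem:cells}
Each $\pre{\Delta^m}$ is contractible, and $\pre{-}$ preserves set-indexed sums and
sequential colimits. Suppose that $X$ admits a map to $\Delta^\infty$ and is obtained
from $X'$ by attaching a set $I$ of $m$-simplices. Then $\pre X$ is the pushout of
\[
 \pre{X'}\longleftarrow I\times\pre{\partial\Delta^m}\longrightarrow
 I\times\pre{\Delta^m}.
\]
\end{lem}
\begin{proof}
A constant map on $\B T\Delta^m$ is constant on all faces. So~\eqref{eq:UP} gives
$(\pre{\Delta^m}\to Y)\simeq Y$, which is the first claim.

The functor $\B T$ preserves sums and sequential colimits by Lemma~\ref{lem:B}.
For it to preserve the cell attachment, each attaching functor
$T\partial\Delta^m\to TX'$ must be faithful. Its composite with
$TX'\to T\Delta^\infty$ is induced by the inclusion of a finite complex in some
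$\Delta^N$, followed by $T\Delta^N\to T\Delta^\infty$. This composite is faithful by
Theorem~\ref{thm:T}, so the attaching functor is faithful too. The functor
$T\partial\Delta^m\to T\Delta^m$ is faithful, and it is bijective on objects unless
its domain is empty. So Lemma~\ref{lem:B} applies.

In all three cases, every simplex of the colimit merely comes from one of the
pieces. Thus a map satisfies the condition in~\eqref{eq:UP} if and only if its
restrictions do. It follows that $\pre{-}$ preserves these colimits as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
(i) Sums and sequential colimits are covered by Lemma~\ref{lem:cells}. Put
$Z:\equiv X\times\Delta^\infty$. Then $|X|$ is the sequential colimit of the types
$\pre{Z^{\le m}}$, and $\pre{Z^{\le m}}$ is naturally the pushout of
\[
 \pre{Z^{<m}}\longleftarrow Z_m\times\pre{\partial\Delta^m}\longrightarrow
 Z_m\times\pre{\Delta^m}.
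\]
The last two terms send a degreewise pushout of types to a pushout. Since
colimits commute, so does each $\pre{Z^{\le m}}$, by induction, and so does $|X|$.

(ii) First, $\pre{cL}$ is contractible for the cone $cL$ on any finite complex $L$,
with apex placed last. Indeed, $c\emptyset$ is a point, and $c(L\cup\sigma)$ is the
pushout of $cL\leftarrow c\partial\sigma\to c\sigma$. Here $c\sigma$ is a simplex, and
the other two terms are covered by induction on the number of simplices.

Now let $X$ be the nerve of a finite poset $P$ with greatest element $\top$.
Then $X\times\Delta^\infty$ is the complex of chains in $P\times\NN$, where
$(p,n)<(p',n')$ means $p\le p'$ and $n<n'$. The subcomplex spanned by
$P\times\{0,\dots,j-1\}$ and $(\top,j)$ is a finite cone. These subcomplexes form an
increasing sequence with union $X\times\Delta^\infty$. So $|X|$ is a sequential
colimit of contractible types.

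(iii) Each $T\Delta^m$ is connected. So a map from $|X|$ to a set is a function on
$X_0\times\NN$ taking equal values at the ends of each edge of
$X\times\Delta^\infty$. Degenerate edges of $X$ show that it is independent of the
second coordinate, so it is the same as a function on $\pi_0X$.
\end{proof}

\subsection{Products, fibers and mapping spaces}

Call a simplicial set $X$ \emph{decidable} if every $X_m$ has decidable equality.
Degeneracy of a simplex is then decidable. So, as in the classical case, the
$m$-skeleton arises from the $(m-1)$-skeleton by a pushout along
$I\times\partial\Delta[m]\to I\times\Delta[m]$, where $I$ is the set of nondegenerate
$m$-simplices. See~\cite{GSS} for this and for the other elementary constructive
facts about simplicial sets that we use.

The \emph{edgewise subdivision} $\esd X$, as in~\cite{BHM}, has
$(\esd X)_k:\equiv X_{2k+1}$, with an operator $\theta:[l]\to[k]$ acting as the
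ordinal sum $\theta*\theta$. Restriction to the first $k+1$ vertices defines the
\emph{front face map} $\esd X\to X$.

\begin{lem}\label{lem:prod}
Let $X$ and $K$ be decidable. Then $|X\times K|\to|X|\times|K|$ and
$|{\esd X}|\to|X|$ are equivalences. In particular, a simplicial homotopy
$X\times\Delta[1]\to Y$ induces a homotopy of maps $|X|\to|Y|$.
\end{lem}
\begin{proof}
As functors of $X$, and of $K$, both sides of each map preserve sums, sequential
colimits and pushouts along complemented inclusions. By induction on skeleta we
may assume $X=\Delta[m]$ and $K=\Delta[m']$. The first map is then a map between
contractible types, by Theorem~\ref{thm:real}(ii). This also gives the claim about
homotopies.

A $k$-simplex of $\esd\Delta[m]$ is a sequence
$i_0\le\dots\le i_k\le j_0\le\dots\le j_k$. For a $k$-simplex $\alpha:[k]\to[1]$ of
$\Delta[1]$, send it to $(\alpha(r)i_r;j_r)_r$, respectively to $(0;\alpha(r)j_r)_r$.
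These two simplicial homotopies connect the identity to a constant map. So
$|{\esd\Delta[m]}|$ is contractible.
\end{proof}

The next result is a version of the lemma behind Quillen's
Theorem~B~\cite{Quillen}. For $p:Y\to X$ and a simplex $x:\Delta[m]\to X$, write
$Y_x$ for the pullback of $Y$ along $x$.

\begin{prop}\label{prop:fib}
Let $X$ be decidable. Suppose that $|Y_v|\to|Y_x|$ is an equivalence for every
simplex $x$ of $X$ and every vertex $v$ of $x$. Then realization preserves the
pullback of $p$ along any map $X'\to X$ with $X'$ decidable. In particular,
$|Y_v|$ is the fiber of $|p|$ over $v$.
\end{prop}
\begin{proof}
Call $p$ \emph{good} if realization preserves its pullback along every vertex
$\Delta[0]\to X$. If $p$ and its base change to $X'$ are both good, then realization
preserves that base change. This can be checked on fibers, and every point of
$|X'|$ is merely equal to a vertex by Theorem~\ref{thm:real}(iii). The hypothesis is
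stable under base change, so it suffices to show that it implies goodness.

For $X=I\times\Delta[m]$ this is immediate, since $|\Delta[m]|$ is contractible.
Next let $X$ have dimension at most $m$, and argue by induction on $m$. Write $X$
as the pushout of
\[
 \mathrm{sk}_{m-1}X\longleftarrow I\times\partial\Delta[m]\longrightarrow
 I\times\Delta[m].
\]
The three base changes of $p$ are good. After realization we thus have a cube
whose top and bottom faces are pushouts, and whose two vertical faces over this
span are pullbacks. By descent the other two vertical faces are pullbacks, so $p$
is good. For general $X$, apply descent for sequential colimits to the skeleta.
\end{proof}

Kan fibrations and Kan complexes come with a chosen filler for each horn.

\begin{lem}\label{lem:kan}
A Kan fibration between decidable simplicial sets satisfies the hypothesis of
Proposition~\ref{prop:fib}.
\end{lem}
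\begin{proof}
We may take the base to be $\Delta[m]$. Let $Y_{\{i\}}$ be the fiber over the vertex
$i$. The inclusion of $Y\times\{1\}\cup Y_{\{0\}}\times\Delta[1]$ in
$Y\times\Delta[1]$ is a sequential composite of pushouts of sums of horn inclusions.
The chosen fillers therefore lift the contraction of $\Delta[m]$ onto $0$ to a
deformation retraction of $Y$ onto $Y_{\{0\}}$. Dually, $Y$ deformation retracts
onto $Y_{\{m\}}$. For any other vertex $i$, apply these two cases to the face
$\{i,\dots,m\}$ and use two-out-of-three.
\end{proof}

\begin{prop}\label{prop:map}
Let $Y$ be a decidable Kan complex, and let $K$ be decidable with finitely many
nondegenerate simplices. Then evaluation induces an equivalence
$|Y^K|\simeq(|K|\to|Y|)$. For a vertex $y$ of $Y$, the homotopy groups of $|Y|$ at $y$
are the combinatorial homotopy groups of $(Y,y)$.
\end{prop}
\begin{proof}
The simplicial set $Y^K$ is decidable, since each of its simplices is determined by
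finitely many simplices of $Y$. The comparison map is the transpose of
$|Y^K|\times|K|\simeq|Y^K\times K|\to|Y|$. It is an equivalence for empty $K$.
It is one for $K=\Delta[m]$, because $Y\to Y^{\Delta[m]}$ is a simplicial homotopy
equivalence. If $K=K'\sqcup_{\partial\Delta[m]}\Delta[m]$, then $Y^K$ is a pullback of
the Kan fibration $Y^{\Delta[m]}\to Y^{\partial\Delta[m]}$. By
Proposition~\ref{prop:fib}, both sides of the comparison map send this pushout to a
pullback. We conclude by induction on the dimension of $K$ and on its number of
nondegenerate simplices.

The simplicial loop space $\Omega Y$ is the fiber of $Y^{\Delta[1]}\to Y\times Y$.
So $|\Omega Y|\simeq\Omega|Y|$, and Theorem~\ref{thm:real}(iii) gives a bijection
$\pi_1Y\to\pi_1|Y|$. It is a homomorphism, because products in $\pi_1Y$ are witnessed
by $2$-simplices and $|\Delta[2]|$ is contractible. Apply this to $\Omega^{k-1}Y$.
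\end{proof}

\section{Classifying types of the classical groups}\label{sec:groups}

Let $\FF$ be $\QQ$, $\QQ(i)$ or the rational quaternions, and let $d=1,2,4$ be its
dimension over $\QQ$.

\begin{thm}\label{thm:BG}
There are pointed connected types $B_n$ for $n:\NN$, with $B_0$ contractible,
pointed maps $\xi_n:B_n\to\Sph_{dn-1}$, and equivalences
\[
 B_n\simeq\sum_{b:B_{n+1}}\xi_{n+1}(b).
\]
For $d=1$, the induced map $B_n\to\Sph_n^\bullet$ is
$b\mapsto(\Sigma\,\xi_n(b),\mathrm N)$, where $\mathrm N$ is the north pole.
\end{thm}

We write $\BO(n)$, $\mathrm{BU}(n)$ and $\mathrm{BSp}(n)$ for $B_n$ in the three cases.
They will be classifying types of simplicial groups of invertible matrices. The
entries of these matrices are rational functions, so that equality is decidable.

\subsection{A simplicial model of the spheres}

Let $\triangle^m$ be the set of $t:\QQ^{m+1}$ with all $t_i\ge0$ and $\sum t_i=1$.
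Its vertices are $e_0,\dots,e_m$. Let $\RR_m$ be the ring of fractions $p/q$, where
$p$ and $q$ are rational polynomial functions on $\triangle^m$ and $q\ge1$ on
$\triangle^m$. Elements of $\RR_m$ are bounded and Lipschitz. An element that is
bounded below by a positive rational is a unit. Precomposition with any rational
affine map $\triangle^k\to\triangle^m$ sends $\RR_m$ to $\RR_k$. In particular, $\RR$ is a
decidable simplicial ring.

We use the maximum norm on $\QQ^N$. Let $P_N\subseteq\RR^N$ consist of those $v$ for
which $\lVert v(t)\rVert$ has a positive lower bound. This is our model of Euclidean
$N$-space without its origin. The \emph{straight-line homotopy} from $v$ to $v'$ is
\[
 \alpha\mapsto(1-\lambda)v+\lambda v',\qquad\text{where }
 \alpha:[m]\to[1]\text{ and }\lambda:\equiv\textstyle\sum_{\alpha(r)=1}t_r .
\]

We need to know that only small simplices matter. Put $c_j(t):\equiv\sum_{i\ge j}t_i$.
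Give $\triangle^m$ the metric $\rho(s,t):\equiv\max_j|c_j(s)-c_j(t)|$, for which its
diameter is at most $1$. Write $s\preceq t$ if $c_j(s)\le c_j(t)$ for all $j$.
The affine map $[p_0,\dots,p_k]:\triangle^k\to\triangle^m$ with vertices $p_r$ is
\[
 t\mapsto p_0+\sum_{r=1}^kc_r(t)(p_r-p_{r-1}).
\]
Hence, if $p_0\preceq\dots\preceq p_k$, it has Lipschitz constant $\rho(p_0,p_k)\le1$.
This applies in particular to the simplicial operators. So for a simplicial subset
$Y\subseteq P_N$ and a rational $L>0$, we get a simplicial subset $Y(L)$ consisting of
the $v$ in $Y$ with
\[
 \lVert v(s)-v(t)\rVert\le L\,\rho(s,t)\,\lVert v(u)\rVert
 \qquad\text{for all }s,t,u .
\]

\begin{lem}\label{lem:small}
If $Y\subseteq P_N$ is closed under precomposition with rational affine maps of
simplices, then $|Y(L)|\to|Y|$ is an equivalence.
\end{lem}
\begin{proof}
Since $Y$ is the union of the $Y(2^jL)$, it suffices to treat the inclusion
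$\iota:Y(L)\to Y(2L)$. In $\triangle^{2k+1}$ put $g_r:\equiv\frac12(e_r+e_{k+1+r})$ for
$0\le r\le k$. Then $g_0\preceq\dots\preceq g_k$ and $\rho(g_0,g_k)\le\frac12$. So
precomposition with $[g_0,\dots,g_k]$ is a simplicial map
$\mu:\esd Y(2L)\to Y(L)$.

Given $\alpha:[k]\to[1]$, let $p_r$ be $e_r$ if $\alpha(r)=0$ and $g_r$ otherwise.
Again $p_0\preceq\dots\preceq p_k$. So for every $L'$, precomposition with
$[p_0,\dots,p_k]$ is a simplicial homotopy $\esd Y(L')\times\Delta[1]\to Y(L')$.
Taking $L'=L$ and $L'=2L$, we see that $\mu\circ\esd\iota$ and $\iota\circ\mu$ are
homotopic to front face maps. These realize to equivalences by
Lemma~\ref{lem:prod}. Thus $|\mu|$ has a section and a retraction. It is therefore
an equivalence, and so is $|\iota|$.
\end{proof}

Write the simplices of $P_{N+1}$ as pairs $(x,h)$ in $\RR^N\times\RR$. Let
$H^\pm\subseteq P_{N+1}$ consist of those for which $\max(\lVert x\rVert,\pm h)$ has a
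positive lower bound. Then $H^+\cap H^-=P_N\times\RR$.

\begin{prop}\label{prop:sphere}
The types $|H^\pm|$ are contractible, the projection $|H^+\cap H^-|\to|P_N|$ is an
equivalence, and $|P_{N+1}|$ is the pushout of
$|H^+|\leftarrow|H^+\cap H^-|\to|H^-|$. Consequently $|P_N|\simeq\Sn{N-1}$ for all $N$.
\end{prop}
\begin{proof}
A straight-line homotopy contracts $\RR$, which gives the second claim.

For the first, we check that the straight-line homotopy from $(x,h)$ to $(0,1)$
stays in $H^+$. Suppose that $\max(\lVert x\rVert,h)\ge\varepsilon$ and $|h|\le M$,
and fix a point of the simplex. If $h\ge\varepsilon$ there, the new last coordinate
is at least $\min(\varepsilon,1)$. If not, then $\lVert x\rVert\ge\varepsilon$. In
that case either $(1-\lambda)(M+1)\le\frac12$, and the new last coordinate is at
least $\frac12$, or else $\lVert(1-\lambda)x\rVert\ge\varepsilon/(2M+2)$.
The case of $H^-$ is symmetric.

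Next, a simplex $v=(x,h)$ of $P_{N+1}(\frac12)$ stays within distance
$\frac12\lVert v(e_0)\rVert$ of $v(e_0)$. So it lies in $H^+$ if $h(e_0)\ge0$, and in
$H^-$ otherwise. Thus $(H^+\cup H^-)(\frac12)=P_{N+1}(\frac12)$, and
Lemma~\ref{lem:small} shows that $|H^+\cup H^-|\to|P_{N+1}|$ is an equivalence.
Theorem~\ref{thm:real}(i) now gives the pushout. So $|P_{N+1}|\simeq\Sigma|P_N|$,
and $P_0$ is empty.
\end{proof}

\subsection{Borel constructions}

Let $\GL_n$ be the decidable simplicial group of invertible $n\times n$ matrices over
$\RR\otimes_\QQ\FF$. It acts on $P_{dn}\subseteq(\RR\otimes\FF)^n$, since the entries of
an inverse matrix are bounded. Let $Q_n$ be the simplicial set of pairs $(v,\ell)$
of a column and a row of length $n$ with $\ell v=1$. The group $\GL_n$ acts on it by
$g(v,\ell):\equiv(gv,\ell g^{-1})$.

\begin{lem}\label{lem:orbit}
There is an equivariant isomorphism $\GL_{n+1}/\GL_n\cong Q_{n+1}$. The equivariant
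projection $Q_{n+1}\to P_{d(n+1)}$ realizes to an equivalence.
\end{lem}
\begin{proof}
The stabilizer of the last basis vector, paired with its dual, is $\GL_n$. So we
must show that the action is transitive in each degree $m$. Given $(v,\ell)$, let
$(v_j,\ell_j)$, for $0\le j\le J$, be its precomposite with
$t\mapsto e_0+\frac jJ(t-e_0)$. Put
\[
 g_j:\equiv v_{j+1}\ell_j+(1-v_{j+1}\ell_{j+1})(1-v_j\ell_j).
\]
Then $g_jv_j=v_{j+1}$ and $\ell_{j+1}g_j=\ell_j$. The formula would give $1$ if the two
pairs were equal, and $v,\ell$ are bounded and Lipschitz. So $g_j-1$ is $O(1/J)$,
uniformly in $j$ and $t$. For large $J$, the determinant of $g_j$ as an
$\RR_m$-linear map is at least $\frac12$, so $g_j$ is invertible. Thus $(v,\ell)$ is in
the orbit of the constant pair $(v_0,\ell_0)$. That pair is in the standard orbit,
by linear algebra over $\FF$.

The projection lands in $P_{d(n+1)}$ because $\ell$ is bounded. It has the section
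$v\mapsto(v,(v^*v)^{-1}v^*)$, where $v^*$ is the conjugate transpose. A straight-line
homotopy in $\ell$ deforms $Q_{n+1}$ onto the image of this section.
\end{proof}

Let $\GL$ be the union of the $\GL_n$. Let $E$ be the simplicial set whose
$m$-simplices are the tuples $(g_0,\dots,g_m)$ of $m$-simplices of $\GL$, with
$\theta^*(g_r)_r:\equiv(\theta^*g_{\theta(r)})_r$. Replacing $g_r$ by $1$ when
$\alpha(r)=0$ is a simplicial contraction, so $|E|$ is contractible. The group $\GL$
acts freely on $E$, diagonally from the right.

For a decidable simplicial set $F$ with an action of $\GL_n$, let
$F\hq\GL_n$ be the quotient of $E\times F$ by $(gh,f)\sim(g,hf)$. It is decidable,
since the only element that can relate $(g,f)$ to $(g',f')$ is $g_0^{-1}g_0'$.
We define
\[
 B_n:\equiv|E/\GL_n|,
\]
pointed at the class of the identity matrix. The pullback of
$F\hq\GL_n\to E/\GL_n$ along the class of an $m$-simplex $g$ is $\Delta[m]\times F$, via
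$(\theta,f)\mapsto[\theta^*g,f]$. The hypothesis of Proposition~\ref{prop:fib} is a
proposition, so it follows from Lemma~\ref{lem:prod}.

Let $\widehat F:B_n\to\UU$ be the family of fibers of $|F\hq\GL_n|\to B_n$. We conclude
that its value at the base point is $|F|$, naturally in $F$. Moreover, if $\GL_{n+1}$
acts on $F$, then restricting the action to $\GL_n$ corresponds to pulling
$\widehat F$ back along $B_n\to B_{n+1}$.

\begin{proof}[Proof of Theorem~\ref{thm:BG}]
The type $B_0=|E|$ is contractible. Each $B_n$ is connected, because $E\to E/\GL_n$ is
surjective on vertices. Put $\xi_n:\equiv\widehat{P_{dn}}$. By
Proposition~\ref{prop:sphere} it is a pointed map to $\Sph_{dn-1}$.
By Lemma~\ref{lem:orbit}, the map
\[
 E/\GL_n\cong Q_{n+1}\hq\GL_{n+1}\longrightarrow P_{d(n+1)}\hq\GL_{n+1}
\]
realizes to a map over $B_{n+1}$ that is an equivalence over the base point.
It is therefore an equivalence, and this is the one required.

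Now let $d=1$. The map just displayed is $[g]\mapsto[g,(0,1)]$. So the induced map
$B_n\to\Sph_n^\bullet$ is the family $\widehat{P_{n+1}}$ for the action of $\GL_n$, with
the section given by the fixed vertex $(0,1)$ of $H^+$. The subsets $H^\pm$ are
invariant under $\GL_n$, and $H^+\cap H^-\to P_n$ is equivariant. The assertions of
Proposition~\ref{prop:sphere} hold for the associated families at the base point
of $B_n$. They are propositions, so they hold at every $b:B_n$. Hence
$\widehat{P_{n+1}}(b)\simeq\Sigma\,\xi_n(b)$, with $\widehat{H^+}(b)$ going to the north
pole.
\end{proof}

\begin{cor}\label{cor:S3}
We have $\Omega\,\mathrm{BSp}(1)\simeq\Sn3$, and $\Sn7$ is an H-space.
\end{cor}
\begin{proof}
For $d=4$, the family $\xi_1$ has fiber $\Sn3$ and contractible total space, which
gives the first claim. Octonion multiplication preserves the sum of squares
multiplicatively, so it defines a unital map $P_8\times P_8\to P_8$.
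Apply Lemma~\ref{lem:prod} and Proposition~\ref{prop:sphere}.
\end{proof}

We may thus define $\mathrm{BSU}(2):\equiv\mathrm{BSp}(1)$, and take $\mathrm{BSO}(n)$ to be
the universal cover of $\BO(n)$.

\begin{rem}\label{rem:model}
These types are the intended ones. In the simplicial model~\cite{KL}, the skeletal
description of $|X|$ identifies it with the usual realization. Elements of $\RR_m$
extend continuously to the real simplex. The resulting map from $P_{N+1}$ to the
singular complex of $\mathbb R^{N+1}\setminus0$ takes $H^\pm$ into the complements of
two closed rays. Comparing pushouts shows, by induction on $N$, that it is a weak
equivalence. Comparing the fiber sequences of Theorem~\ref{thm:BG} with their
topological counterparts then shows, by induction on $n$, that $B_n$ is the
classifying space of the Lie group $\GL_n(\FF\otimes\mathbb R)$. That group
deformation retracts onto $\OO(n)$, $\mathrm U(n)$ or $\mathrm{Sp}(n)$.
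\end{rem}

\section{Symmetries of the $n$-sphere}\label{sec:n}

In this section we prove the first two parts of Theorem~\ref{thm:main}.

\subsection{The whole homotopy type}

Let $Y_n$ be obtained from $\partial\Delta[n+1]$ by freely adjoining a filler for every
horn, repeating this step for each natural number, and taking the union. Each step
is a complemented inclusion of decidable simplicial sets. So $Y_n$ is a decidable
Kan complex: a horn is filled at the first stage that contains it. Put
$M_n:\equiv Y_n^{\partial\Delta[n+1]}$, pointed at the inclusion.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
A horn is a cone. The induction on cones in the proof of
Theorem~\ref{thm:real}(ii), now with the simplices $\Delta[m]$, shows that its
realization is contractible. Hence $|\partial\Delta[n+1]|\to|Y_n|$ is an equivalence.
Also, $\partial\Delta[n+1]$ is the union of a horn and $\Delta[n]$ along
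$\partial\Delta[n]$. So $|\partial\Delta[n+1]|\simeq\Sigma|\partial\Delta[n]|$, and this is
$\Sn n$ by induction. Proposition~\ref{prop:map} gives
$|M_n|\simeq(\Sn n\to\Sn n)$, with the inclusion going to the identity. The same
proposition, applied to the Kan complex $M_n$, identifies the homotopy groups.
Finally, $\Sn n=\Sn n$ is a union of components of $\Sn n\to\Sn n$.
\end{proof}

For $n\ge1$ it follows that $\Sn n=\Sn n$ is the realization of the two components of
$M_n$ of degree $\pm1$.

\subsection{The action of the orthogonal group}

Put $J_n:\equiv\Omega\,\xi_{n+1}$, and let $s_n:\Sph_{n-1}\to\Sph_n^\bullet$ be
$X\mapsto(\Sigma X,\mathrm N)$. Theorem~\ref{thm:BG} provides a pullback square of
connected types
\begin{equation}\label{eq:square}
\begin{tikzcd}[column sep=large]
 \BO(n)\ar[r,"s_n\circ\,\xi_n"]\ar[d] & \Sph_n^\bullet\ar[d]\\
 \BO(n+1)\ar[r,"\xi_{n+1}"'] & \Sph_n
\end{tikzcd}
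\end{equation}
whose vertical maps have fiber $\Sn n$.

The loop space of $\Sph_n^\bullet$ is the type of pointed self-equivalences of $\Sn n$.
For $n\ge1$, it is equivalent to the two components of $\Omega^n\Sn n$ of degree
$\pm1$. Hence $\pi_1\Sph_n^\bullet=\{\pm1\}$ and $\pi_2\Sph_n^\bullet\cong\pi_{n+1}\Sn n$.
In particular $\Sph_1^\bullet$ is a $1$-type and $\pi_2\Sph_2^\bullet\cong\ZZ$.

By \cite[Thm.~2.1]{CBKB}, $\Sph_1$ is a $2$-type with $\pi_1=\{\pm1\}$, and its universal
cover $K$ is a $K(\ZZ,2)$. We treat elements $C:K$ as circles. The type
$\sum_{C:K}C$ is the universal cover of $\Sph_1^\bullet$, so it is contractible.

\begin{lem}\label{lem:s}
The map $s_n$ is an equivalence for $n\le1$ and a $2$-equivalence for all $n$.
\end{lem}
\begin{proof}
For $n=0$ both types are contractible. For $n=1$ both classify $\ZZ/2$, and the
suspension of the swap of $\Sn0$ has degree $-1$. For $n\ge2$, suspension preserves
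degrees \cite[Thm.~4.1]{CBKB}, so $s_n$ is bijective on $\pi_1$. It remains to
consider $\pi_2$.

Let $n\ge3$. Suspension from $\Sn{n-1}\to_*\Sn{n-1}$ to $\Sn n\to_*\Sn n$ is
$0$-connected \cite[Cors.~4.6 and 4.10]{CBKB}. So the composite
$\Sph_{n-1}^\bullet\to\Sph_{n-1}\to\Sph_n^\bullet$ is surjective on $\pi_2$, and hence so is
$s_n$. The groups $\pi_2\Sph_{n-1}$ and $\pi_2\Sph_n^\bullet\cong\pi_2\Sph_n$ both have
order two \cite[Thm.~7.7]{CBKB}. So $\pi_2(s_n)$ is bijective.

Let $n=2$, and say that $\pi_2(s_2):\ZZ\to\ZZ$ is multiplication by $\nu$.
By flattening, $W:\equiv\sum_{C:K}\Sigma C$ is the pushout of
$K\leftarrow\mathbf1\to K$, the two copies of $K$ being the sections at the poles.
The wedge inclusion $K\vee K\to K\times K$ has fiber $\Sn1*\Sn1\simeq\Sn3$. So $\pi_2W$
is free on the images $g_{\mathrm N},g_{\mathrm S}$ of a generator of $\pi_2K$ under the
two sections. The exact sequence of $\Sn2\to W\to K$ shows that the fiber represents
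$\pm(g_{\mathrm N}-g_{\mathrm S})$.

Map $W$ to $\Sph_2^\bullet$ by $(C,x)\mapsto(\Sigma C,x)$. On the north section this is
$s_2$. On the south section it is homotopic to $s_2$, by exchanging the poles.
So $g_{\mathrm N}$ and $g_{\mathrm S}$ both map to $\pm\nu$, where the signs allow for
changes of base point. The fiber inclusion $\Sn2\to\Sph_2^\bullet$ therefore
represents $0$ or $\pm2\nu$. But the cokernel of $\pi_2\Sn2\to\pi_2\Sph_2^\bullet$ is
$\pi_2\Sph_2$, which has order two \cite[Thm.~7.4]{CBKB}. Hence $\nu=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The fiber sequence is the left side of~\eqref{eq:square}. The vertical maps of that
square are surjective, so the bottom map is an equivalence whenever the top map is.
Starting from $\xi_0$, which is a map of contractible types, Lemma~\ref{lem:s} shows
that $\xi_1$ and $\xi_2$ are equivalences.

Let $n\ge2$, and suppose that $\xi_n$ is a $2$-equivalence. By Lemma~\ref{lem:s}, so is
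the top map of~\eqref{eq:square}. The fiber $\Sn n$ is simply connected. So in each
column the two types have the same $\pi_1$, and $\pi_2$ of the base is the cokernel of
the map from $\pi_2\Sn n$ to $\pi_2$ of the total space. Hence $\xi_{n+1}$ is a
$2$-equivalence, and $J_n$ is a $1$-equivalence.
\end{proof}

\section{Symmetries of the $2$-sphere}\label{sec:2}

We now prove Theorem~\ref{thm:main}(iii), which is Hansen's theorem. We first split
off $\OO(3)$ and then identify it.

\begin{prop}\label{prop:split}
There is an equivalence $\OO(3)\times\widetilde\Omega\simeq(\Sn2=\Sn2)$ which restricts
to $J_2$ on the first factor.
\end{prop}
\begin{proof}
The map $s_2\circ\xi_2:\BO(2)\to\Sph_2^\bullet$ is a $2$-equivalence whose domain is a
$2$-type. So it has a retraction $t$, which exhibits $\BO(2)$ as the $2$-truncation of
$\Sph_2^\bullet$. Let $b_0$ be the base point of $\BO(2)$. Define the type of
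\emph{frames} of $X:\Sph_2$ by
\[
 \Fr(X):\equiv\sum_{x:X}\bigl(t(X,x)=b_0\bigr).
\]
Transport gives an action of $\Sn2=\Sn2$ on $\Fr(\Sn2)$.

By~\eqref{eq:square}, the type $\sum_{b:\BO(3)}\Fr(\xi_3(b))$ is the fiber of
$t\circ s_2\circ\xi_2=\id$, so it is contractible. The point $b_0$ provides a frame
$f_0:\Fr(\Sn2)$. It follows that $g\mapsto J_2(g)\cdot f_0$ is an equivalence
$\OO(3)\simeq\Fr(\Sn2)$.

Let $\mathrm{St}$ be the fiber over $f_0$ of the map $h\mapsto h\cdot f_0$ from
$\Sn2=\Sn2$ to $\Fr(\Sn2)$. The map
\[
 \OO(3)\times\mathrm{St}\to(\Sn2=\Sn2),\qquad(g,h)\mapsto J_2(g)\circ h,
\]
lies over the equivalence $\OO(3)\simeq\Fr(\Sn2)$. On the fiber over $g$ it is
translation by $J_2(g)$, which is an equivalence from $\mathrm{St}$ to the fiber over
$J_2(g)\cdot f_0$. So the map is an equivalence.

Finally, $\mathrm{St}$ is the loop space of $\sum_X\Fr(X)$. That type is the fiber of $t$,
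which is the $2$-connected cover of $\Sph_2^\bullet$. So $\mathrm{St}$ is the universal
cover of the identity component of $\Sn2\to_*\Sn2$. All components of
$(\Sn2\to_*\Sn2)\simeq\Omega^2\Sn2$ are equivalent by translation, and thus
$\mathrm{St}\simeq\widetilde\Omega$.
\end{proof}

The projective space $\RP^m$ of~\cite{BR17} is the total space of the family over
$\RP^\infty\equiv\Sph_0$ that sends $a$ to the join of $m+1$ copies of $a$.

\begin{lem}\label{lem:RP3}
The fiber of a pointed map $\Sn2\to K$ of degree $\pm2$ is $\RP^3$.
\end{lem}
\begin{proof}
The swap, applied to both factors of $\Sn0*\Sn0\simeq\Sn1$, has degree $1$. So
$a\mapsto a*a$ lifts to a pointed map $\delta:\RP^\infty\to K$. Since $\sum_{C:K}C$ is
contractible, the fiber of $\delta$ is $\RP^1\simeq\Sn1$. The fiber of a null map would
be $\RP^\infty\times\Sn1$, so $\delta$ is not null. The fiber inclusion
$\beta:\RP^\infty\to K$ of the doubling map $K\to K$ also has fiber $\Sn1$, so it is not
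null either.

Pointed maps $\RP^\infty\to K$ form a set, as there is no nontrivial homomorphism
$\ZZ/2\to\ZZ$. This set is $H^2(\RP^\infty;\ZZ)$. It embeds in $H^2(\RP^2;\ZZ)=\ZZ/2$,
because $\RP^2\to\RP^\infty$ has simply connected fibers. Hence $\delta=\beta$.

By flattening, $\sum_{C:K}C*C$ is the suspension of $\sum_{C:K}C\times C\simeq\Sn1$, so
it is $\Sn2$. Its projection $\gamma:\Sn2\to K$ has fiber $\Sn3$, and thus has degree
$\pm1$. Now $\RP^3\simeq\sum_a\delta(a)*\delta(a)$ is the pullback of $\gamma$ along
$\beta$, which is the fiber of $2\gamma$. Pointed maps $\Sn2\to K$ are determined by
their degree, and changing its sign does not change the fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
The first equivalence is Proposition~\ref{prop:split}. The type $\OO(3)$ is the fiber
of $\Sn2\to\BO(2)\simeq\Sph_1$. On $\pi_2$ this map has cokernel
$\pi_2\BO(3)\cong\ZZ/2$, so its lift to $K$ has degree $\pm2$. The fiber of the lift is
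the identity component of $\OO(3)$, and it is $\RP^3$ by Lemma~\ref{lem:RP3}.
There is one other component, and translation by the nontrivial element of
$\OO(1)$ identifies it with the first.
\end{proof}

\begin{cor}
For all $k\ge2$ we have $\pi_k(\Sn2=\Sn2)\cong\pi_k\Sn3\times\pi_{k+2}\Sn2$.
\end{cor}
\begin{proof}
The type $\RP^3$ is covered by $\Sn3$, and $\widetilde\Omega$ covers a component of
$\Omega^2\Sn2$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have identified $\Sn n=\Sn n$ with its classical model for all $n$, constructed
the action of $\OO(n+1)$ on $\Sn n$ as a homomorphism of higher groups, and obtained
the product decomposition for $n=2$.

That decomposition does not extend to higher dimensions. In the simplicial model,
the rational homotopy groups of the identity component of $\Sn n=\Sn n$ have total
rank one for $n\ge1$. Those of $\mathrm{SO}(n+1)$ have total rank
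$\lfloor(n+1)/2\rfloor$. So for $n\ge3$ the map $J_n$ has no retraction there, and by
Remark~\ref{rem:model} none can be constructed in type theory. For such $n$,
Theorem~\ref{thm:main}(i) reduces the homotopy groups of $\Sn n=\Sn n$ to the classical
combinatorial problem; it does not give a closed formula for them.

Our realization applies to simplicial \emph{sets}, and we make no claim about
defining semi-simplicial types. We also do not address the EHP sequences
discussed in~\cite[Sec.~8]{CBKB}. The proofs above have not been checked in a
proof assistant. With $\BO(n)$ and $\mathrm{BU}(n)$ available for variable $n$, one can
now form their colimits, and a natural next question is to prove Bott periodicity
for them.

\end{document}
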